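# Exact Minimum-Cut Oracles for Directed Planar and Surface-Embedded Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a directed planar graph with integer capacities can be preprocessed in near-linear time so that the exact minimum $s$-$t$ cut value of any pair can be found in $\tilde O(\sqrt n)$ time. The best previous exact oracle needed more than $n^{5/3}$ preprocessing time to achieve any sublinear query time. The result extends to directed graphs of genus $g$, with polynomial dependence on $g$. For planar digraphs we also obtain a full time–space trade-off and the first exact dynamic oracle with sublinear update and query time. All algorithms are deterministic.

## 1. Introduction

Let $\lambda(s,t)$ be the minimum capacity of an $s$-$t$ cut in an $n$-vertex graph. Capacities are integers in $[0,U]$, and $\tilde O$ hides factors polynomial in $\log(nU)$. A *minimum-cut oracle* returns $\lambda(s,t)$ for any query pair.

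### Previous work

In undirected graphs, a Gomory–Hu tree gives an optimal oracle. It can be built in near-linear time for planar graphs [BSW], in $2^{O(g^2)}n\log^3 n$ time for genus $g$ [BENW], and now in almost-linear time for all graphs [ALPS].

Directed graphs have no such tree. Łącki, Nussbaum, Sankowski and Wulff-Nilsen [LNSW] showed that a planar digraph can have $\Theta(n^2)$ distinct cut values. They computed all of them in $\tilde O(n^2)$ time, and asked whether subquadratic preprocessing allows constant query time.

The best known oracles for planar digraphs are due to Karczmarz [Kar]; see also the recent account in [FGMPP]. We know of no earlier nontrivial oracle for digraphs of positive genus.

| Problem | Best previous bound [Kar] | This paper (all exact) |
|---|---|---|
| Exact oracle | $\tilde O(nr)$ preprocessing, $\tilde O(n^{3/2}/r^{3/4})$ query | $\tilde O(n^2/r)$ preprocessing, $\tilde O(\sqrt r)$ query |
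| Near-linear preprocessing | $(1-\varepsilon)$-approximate, $\tilde O(n^{3/4})$ query | $\tilde O(\sqrt n)$ query |
| $n$ given pairs | $\tilde O(n^{13/7})$ | $\tilde O(n^{4/3})$ |
| Capacity updates and queries | $(1-\varepsilon)$-approximate, $\tilde O(n^{6/7})$ | $\tilde O(n^{2/3})$ |

### New results

**Theorem 1.** For planar digraphs the following hold deterministically.

1. For every $r\in[1,n]$ there is an exact oracle with $\tilde O(n^2/r)$ preprocessing time and space and $\tilde O(\sqrt r)$ query time. In particular, $\tilde O(n)$ preprocessing gives $\tilde O(\sqrt n)$ query time.
2. The cut values of any $k$ distinct pairs can be computed in $\tilde O(n+(nk)^{2/3})$ time.
3. After $\tilde O(n)$ preprocessing, capacity updates and exact queries take $\tilde O(n^{2/3})$ worst-case time each.

**Theorem 2.** For a digraph cellularly embedded on an orientable surface of genus $g\ge1$, there is a deterministic exact oracle with $\mathrm{poly}(g)\,\tilde O(n)$ preprocessing time and space and $\mathrm{poly}(g)\,\tilde O(\sqrt n)$ query time.

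Thus $\sqrt n$ arbitrary maximum-flow values cost about as much as one, and query time $\tilde O(n^\varepsilon)$ needs only $\tilde O(n^{2-2\varepsilon})$ preprocessing. The constant-time question of [LNSW] remains open, as does the case of real capacities.

A matrix $A$ is *Monge* if $A(i,j)+A(i',j')\le A(i,j')+A(i',j)$ whenever $i<i'$ and $j<j'$. A *Monge graph* is a list of Monge matrices whose rows and columns are named by vertices. Entry $(i,j)$ is the weight of an arc from the vertex of row $i$ to the vertex of column $j$. The *size* of the graph is the total number of rows and columns. Entries are read on demand.

**Theorem 3.** Given a Monge graph of size $N$ with integer weights in $[-W,W]$, one can decide whether it has a negative cycle, and if it has none compute the distances from a given source, in deterministic time $N\,\mathrm{polylog}(NW)$.

After the usual preprocessing, the dense distance graphs of Fakcharoenphol and Rao [FR] are Monge graphs of size near-linear in their number of vertices. Theorem 3 therefore gives the bound that Karczmarz asked for; his algorithm takes $\tilde O(N^{3/2})$ time.

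### Approach

A planar flow of value $\tau$ exists exactly when the dual graph, with lengths depending on $\tau$, has no negative cycle [MN, Eri]. We run this test on precomputed summaries of pieces of the graph, using Theorem 3.

The obstacle to exact answers is that distances inside a piece depend on the unknown $\tau$. In the plane, we show that it suffices to store shortest walks of both *parities* for values of $\tau$ near powers of two (Lemma 6). On surfaces, we show that an annulus has a single small summary valid for every amount of flow through it (Lemma 7).

Section 2 adapts Li's padded decomposition [Li], which builds on [BNW], to the data structures of [FR]. Cyclic covers were used for shortest-cycle problems in [EN]. Section 6 uses the homology formulation of flows from [CEN].

## 2. Negative cycles in Monge graphs

In this section $\tilde O$ hides factors polynomial in $\log(NW)$. A potential $p$ is *feasible* for weights $a$ if $a_p(uv):=a(uv)+p(u)-p(v)\ge0$ on every arc.

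Monge graphs are closed under taking induced subgraphs, reversing all arcs, applying a potential, and adding a constant to all weights. We use only these operations. In particular, we avoid truncating negative weights to zero, which is done in [BNW, Li] and can destroy the Monge property.

We may assume that every vertex names at most three rows or columns. To achieve this, make one copy of the vertex per occurrence, and join the copies in a cycle of zero-weight arcs, each a $1\times1$ matrix.

The position of the leftmost row minimum of a Monge matrix is nondecreasing in the row, and likewise for columns. Hence divide and conquer relaxes all arcs once, or tests a potential, in $\tilde O(N)$ time.

**Lemma 1.** Suppose the weights are nonnegative. After $\tilde O(N)$ initialization, we can delete a vertex in $\tilde O(1)$ time. We can also run Dijkstra's algorithm from any remaining vertex, forward or backward, stopping at any point, in $\tilde O(1)$ amortized time per settled vertex.

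*Proof.* Call a column *active* if its vertex is neither deleted nor settled. For each matrix keep a balanced binary tree on its columns. At each node, store the first row whose leftmost minimum over the node's active columns lies in the right child. A row minimum over a node is found by one descent, and a row minimum over the active columns of an interval by $O(\log N)$ descents. When a column changes status, recompute the stored rows along its root path by binary search.

During a search, column $j$ is *owned* by the first settled row $i$ minimizing $\mathrm{dist}(i)+A(i,j)$. The owner is nondecreasing in $j$, so each row owns an interval. A newly settled row finds its interval by binary search. This removes some intervals and shortens at most two.

A global priority queue holds the best active column of each interval, and its minimum is the next vertex to settle. Settling a vertex affects at most three rows and columns, and each interval is removed only once. When the search stops, undo its changes. Backward searches use the transposed matrices. ∎

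**Lemma 2.** Let $\Gamma$ be a Monge graph with nonnegative weights. Let $D>0$, $0<\varepsilon\le 1/10$ and $\kappa=\lceil\log_{1+\varepsilon}N\rceil+1$. Given a vertex set $X$, in $\tilde O(\kappa|X|)$ time we can find at most four sets $X_i\subseteq X$ such that:

1. $\sum_i|X_i|\le(1+2\varepsilon)|X|$.
2. For each $i$, either $|X_i|\le0.8|X|$, or all distances in $\Gamma$ between vertices of $X_i$ are at most $D/2$.
3. Every path of weight at most $D$ in $\Gamma[X]$ can be split, by deleting arcs, into at most $5(4\kappa+1)$ subpaths, each inside one $X_i$.

*Proof.* Put $\Delta=D/(4\kappa)$. Start with $Z=X$ and $X_1=\emptyset$. While $|X\setminus Z|<|X|/4$, do the following.

Pick $v\in Z$ and grow forward balls from $v$ in $\Gamma[Z]$, with radii $0,\Delta,2\Delta,\dots$. Stop at the first two consecutive balls $B^+\subseteq \bar B^+$ with $|\bar B^+|\le(1+\varepsilon)|B^+|$. The larger radius is at most $\kappa\Delta=D/4$. Define $B^-\subseteq\bar B^-$ in the same way with backward balls.

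Run the two searches in lockstep, so that the smaller padded ball $\bar B$ is found first. If $|\bar B|\le|X|/2$, add $\bar B$ to $X_1$, delete its core $B$ from $Z$, and charge the time to $B$. Otherwise finish both searches and leave the loop early.

Throughout, $|X_1|\le(1+\varepsilon)|X\setminus Z|$ and $|X_1|\le(1+\varepsilon)|X|/4+|X|/2\le0.8|X|$. If the loop ends normally, output $X_1$ and $Z$. If it ends early, output

$$X_1,\qquad Z\setminus B^+,\qquad \bar B^+\cap\bar B^-,\qquad \bar B^+\setminus B^-.$$

In that case $|B^\pm|>0.45|X|$, so the second and fourth sets are small. Any two vertices of the third set are joined through $v$ within distance $D/2$. The last three sets have total size at most $(1+2\varepsilon)|Z|$. This proves (1) and (2).

For (3), split the path greedily into at most $4\kappa+1$ subpaths of weight at most $\Delta$, and fix one of them. Consider the deleted cores in order. If the remaining part of the subpath meets a forward core, its suffix from the first meeting lies in the padded ball, and we remove that suffix. For a backward core we remove a prefix in the same way. We end with a prefix and a suffix in $X_1$ and a middle part in the final $Z$.

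If the loop ended early, split the middle part further. Before its first visit to $B^+$ it lies in $Z\setminus B^+$, and from then on in $\bar B^+$. The latter portion lies in $\bar B^-$ up to its last visit to $B^-$, and avoids $B^-$ afterwards. This gives at most five parts. ∎

**Lemma 3.** If $w\ge0$ and every cycle has mean $w$-weight at least 2, then a feasible potential for $w-1$ can be found in $\tilde O(N)$ time. Without the condition on cycles, the algorithm returns a feasible potential or reports failure within the same time.

*Proof.* Assume the condition on cycles. Call $(X,D)$ *valid* if every simple path in $\Gamma[X]$ of nonpositive $(w-1)$-weight has at most $D$ arcs. The pair $(V,N)$ is valid, and validity passes to subsets of $X$.

The pair $(X,D)$ is also valid if all $w$-distances between vertices of $X$ are at most $D$. Indeed, such a path with $h$ arcs has $w$-weight at most $h$. Closing it gives a closed walk with at least $h$ arcs and weight at most $h+D$, so $2h\le h+D$.

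We compute a feasible potential on $\Gamma[X]$ for valid $(X,D)$ recursively. If $X=\emptyset$ or $D<1$, zero is feasible. Otherwise apply Lemma 2 to $w$. Recurse on $(X_i,D)$ if $X_i$ is small, and on $(X_i,D/2)$ if not.

Then set $y=0$ on $X$ and repeat the following round $5(4\kappa+1)$ times, with weights $w-1$:

- For each $i$, run Dijkstra's algorithm in $\Gamma[X_i]$ with initial labels $y$, using the recursively computed potential. The initial labels are supplied by a new source with a one-row matrix.
- Relax every arc of $\Gamma[X]$ once.

A minimum-weight walk in $\Gamma[X]$ ending at $v$ is a simple path of nonpositive weight. By validity its $w$-weight is at most $D$. By Lemma 2(3), the final $y(v)$ equals its $(w-1)$-weight. Hence $y$ is feasible.

The recursion has depth $O(\log N)$. Taking $\varepsilon=\Theta(1/\log N)$ keeps the total size on each level $O(N)$. Finally, test every computed potential and report failure if one is infeasible. This makes the time bound unconditional. ∎

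*Proof of Theorem 3.* Let $a$ be the weights. Maintain $p$ and a power of two $\eta$ with $a_p\ge-\eta$, starting from $p=0$ and $\eta=\Theta(W)$.

Apply Lemma 3 to $w=2(a_p+\eta)/\eta$. If $a$ has no negative cycle, the condition on cycles holds, so failure proves that a negative cycle exists. Otherwise we obtain $y$, and $p'=p+\eta y/2$ satisfies $a_{p'}\ge-\eta/2$. Since $|y|=\tilde O(N)$, all numbers have $O(\log(NW))$ bits.

Stop when $\eta<1/N$. Every simple cycle now has integer weight greater than $-1$, so none is negative. Dijkstra's algorithm on $a_p+\eta$ gives the distances for $a+\eta$, and rounding them down gives the distances for $a$. ∎

## 3. Shortest walks with prescribed flux

Let $K$ be a connected graph drawn on the sphere. Each edge consists of two opposite *darts*, and each dart has an integer capacity $c\ge0$.

A *flux* $\omega$ gives each dart its signed number of crossings with a fixed curve whose endpoints lie off $K$. Every simple cycle has flux $0$ or $\pm1$. We count a dart followed by its reverse as a simple cycle.

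The *label* of a walk is its pair $(c,\omega)$ of total capacity and total flux. We write
$$\ell_\tau=c-\tau\omega.$$

A *labelled Monge graph* has such a label on each arc. In each of its matrices, $c$ must be Monge and $\omega$ must be *additive*, meaning $\omega(i,j)=x_i+y_j$ with integers $x_i,y_j$. Under the weights $\ell_\tau$ it is then a Monge graph for every $\tau$.

A *dyadic block* of a matrix is its intersection with an aligned $2^h\times2^h$ square. Its size is its number of rows plus columns.

**Lemma 4.** Give the darts of $K$ lengths with no negative cycle. Extend $K$ to a plane graph by two new vertices: $\alpha$, joined to $u_1,\dots,u_a$ in counterclockwise order, and $\beta$, joined to $v_1,\dots,v_b$ in clockwise order. Repetitions are allowed. Let $x,y$ be points off this graph.

Then there are simple shortest paths $\pi_{ij}$ from $u_i$ to $v_j$ in $K$, and a partition of $[a]\times[b]$ into dyadic blocks of total size $\tilde O(a+b)$, such that on each block:

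1. the lengths of the $\pi_{ij}$ form a Monge matrix;
2. for every curve from $x$ to $y$, all the paths $P_{ij}=\alpha\pi_{ij}\beta$ have the same signed crossing number with it.

*Proof.* We start with a counting fact. Suppose an integer matrix of size $m$ is monotone in each coordinate and has range at most 2. Along any diagonal of dyadic blocks of side $2^h$, taken in the direction in which both coordinates increase the entries, at most two blocks are nonconstant. So there are $O(m/2^h)$ nonconstant blocks of side $2^h$. It follows that the matrix splits into constant dyadic blocks of total size $O(m\log m)$.

Choose the $\pi_{ij}$ as the unique shortest paths after a generic, sufficiently small, positive perturbation of the lengths.

For fixed $i$, the paths $P_{ij}$ form a tree together with $b$ edges at $\beta$. This plane graph has $b$ faces, one for each angle at $\beta$. Let $F_{ij}$ be the face between edges $j$ and $j+1$; its boundary is $\pm(P_{i,j+1}-P_{ij})$. Symmetrically, for fixed $j$, let $F'_{ij}$ be the face between edges $i$ and $i+1$ at $\alpha$.

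Let $z_\alpha$ be a point very near $\alpha$, in the angle between its last and first edges. Define $z_\beta$ likewise. Then $z_\beta$ lies in no $F_{ij}$, and $z_\alpha$ lies in no $F'_{ij}$.

Let $\theta_{zz'}(i,j)$ be the signed crossing number of $P_{ij}$ with a fixed curve from $z$ to $z'$. With signs independent of $i$ and $j$,

$$\theta_{zz'}(i,j+1)-\theta_{zz'}(i,j)=\pm\big([z\in F_{ij}]-[z'\in F_{ij}]\big),$$
$$\theta_{zz'}(i+1,j)-\theta_{zz'}(i,j)=\pm\big([z\in F'_{ij}]-[z'\in F'_{ij}]\big).$$

A point lies in at most one $F_{ij}$ for each $i$, and in at most one $F'_{ij}$ for each $j$. Hence $\theta_{z_\alpha z_\beta}$ is monotone in each coordinate, with at most one unit step in each row and column. Split the grid into blocks on which it is constant.

For steps within such a block, $z_\alpha$ lies in neither $F_{ij}$ nor $F'_{ij}$. So on the block, $\theta_{xz_\alpha}$ and $\theta_{yz_\alpha}$ are also monotone with range at most 2. Split twice more to make them constant. The increments of $\theta_{xy}$ are those of $\theta_{xz_\alpha}-\theta_{yz_\alpha}$, which proves (2).

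For (1), consider an adjacent $2\times2$ submatrix of a block. Suppose $\pi_{i,j+1}$ and $\pi_{i+1,j}$ were vertex-disjoint. Then $P_{i,j+1}-P_{i+1,j}$ would be a simple closed curve. Since the orders at $\alpha$ and $\beta$ are opposite, this curve would separate $z_\alpha$ from $z_\beta$. That contradicts the constancy of $\theta_{z_\alpha z_\beta}$. So the two paths meet, and exchanging their suffixes gives the Monge inequality. ∎

A *port* of $K$ is a dangling half-edge at one of its vertices. A face containing a port is a *hole*. A walk between two ports means a walk between their vertices.

**Lemma 5.** Fix a constant $\nu\ge2$. Let $K$ have $k$ ports in $O(1)$ holes, with known cyclic orders. Let $\sigma=a/M$ in lowest terms, where $M>2\nu\sum_e|\omega(e)|$, and suppose $\ell_\sigma$ has no negative cycle.

Suppose we are given, for all ports $p,q$ and residues $b$ modulo $\nu$, the least $\ell_\sigma$-length of a $p$-$q$ walk with flux congruent to $b$. Then in $\tilde O(k^2)$ time we can build a labelled Monge graph of size $\tilde O(k)$ with one arc for each finite such length, labelled by a walk attaining it.

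*Proof.* Each finite length is attained by a simple path in the cover with vertex set $V(K)\times\mathbb Z_\nu$, in which a dart adds its flux to the second coordinate. The projected walk uses each edge at most $\nu$ times, so $|\omega|<M/2$. Since $M\ell_\sigma\equiv-a\omega\pmod M$, the length determines the label of every such walk.

Partition the ordered pairs of distinct ports into products $I\times J$ of disjoint intervals of ports, of total size $O(k\log k)$. Use one product for each ordered pair of distinct holes, and repeated halving within a hole. Pairs $(p,p)$ become $1\times1$ matrices. For each product, we can draw $\alpha$ and $\beta$ inside the holes, joined to $I$ and $J$. Order the rows and columns as in Lemma 4.

Let $A_0$ be the distance matrix on $I\times J$, and let $\Omega_0$ be the corresponding matrix of fluxes. For $0<d<\nu$, let $A_d(p,q)$ be the given length for the residue $\Omega_0(p,q)+d$, and let $\Omega_d(p,q)$ be its flux. Call a block *good for $d$* if $A_d$ is Monge and $\Omega_d$ is additive on it. Then the capacities $A_d+\sigma\Omega_d$ are Monge too.

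We claim that for each $d$ with finite entries there is a partition into good dyadic blocks of total size $\tilde O(|I|+|J|)$. Let $\gamma$ be the curve defining $\omega$, with endpoints $x,y$. Lemma 4 proves the claim for $d=0$, because the edges at $\alpha$ and $\beta$ contribute only row and column terms to the crossing number.

If all cycles have flux zero, then $A_d$ is infinite for $d\ne0$. Otherwise $x\ne y$ and the cover of $K$ is connected. It is drawn in the $\nu$-fold cyclic cover of the sphere branched at $x$ and $y$, which is again a sphere.

Consider one of the blocks just found, with constant crossing number $\theta$. On it, $A_d$ is the distance matrix in the cover from the neighbours of $(\alpha,0)$ to the neighbours of $(\beta,\theta+d)$. Apply Lemma 4 in the cover, with the two branch points. We may assume that $\gamma$ visits $x,y$ only at its ends, so it has $\nu$ lifts joining the branch points. The crossing number of a projected path with $\gamma$ is the sum of its crossing numbers with these lifts. So $\Omega_d$ is additive on each resulting block, which proves the claim.

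The algorithm subdivides blocks from the top down until they are good, testing adjacent $2\times2$ submatrices. This takes $\tilde O(k^2)$ time and gives a partition at least as coarse as the one in the claim. ∎

## 4. Summaries of planar regions

Merge parallel arcs and add edges of capacity zero, so that $G=(V,E)$ is a simple triangulation with a capacity on each dart. Identify each dart with the dual dart crossing it from left to right. Let $\Lambda=6nU+1$, which exceeds the total capacity.

A walk from $s$ to $t$ in $G$ defines a flux $\omega$ on the dual graph: $\omega(d)$ is the net number of times the walk uses $d$. A simple dual cycle of more than two darts consists of the darts leaving some vertex set $S$, and has flux $[s\in S]-[t\in S]$. Conversely, the darts leaving any vertex set decompose into simple dual cycles. Therefore

$$\lambda(s,t)=\min\{c(C): C\text{ is a simple dual cycle with }\omega(C)=1\}.$$

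Every walk used to define a flux will have $O(n)$ edges. Fix an integer $M$ greater than four times this bound. The *thresholds* are the numbers $2^j-1/M$ for integers $0\le j\le\log_2\Lambda$.

A *region* is an edge set $Y\subseteq E$, and $Y^*$ is the subgraph of the dual formed by its edges. A *port* of $Y$ is a pair $(f,e)$, where $f$ is a triangle with a side in $Y$ and $e$ is a side of $f$ outside $Y$. We draw it as the half-edge from $f$ towards $e$.

Call $Y$ *tame* if its port edges lie in $O(1)$ components of $(V,E\setminus Y)$. Then each component of $Y^*$ has $O(1)$ holes.

The cyclic orders of the holes can be found from the list of ports alone. The port after $(f,e)$ is reached by rotating around an endpoint of $e$, starting into $f$, until the first edge outside $Y$. That edge is a port edge, so it suffices to sort the port edges around their endpoints.

**Definition.** A *summary* of a region $Y$ with $k$ ports, for the flux $\omega$, consists of:

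- the least capacity $\lambda_Y$ of a simple cycle of flux 1 in $Y^*$, with $\lambda_Y=\Lambda$ if there is none;
- for every threshold $\sigma<\lambda_Y$, a labelled Monge graph $\Gamma_\sigma(Y)$ of size $\tilde O(k)$ on the triangles that have ports.

Each $\Gamma_\sigma(Y)$ must satisfy two conditions.

- **(S1)** Every arc has the label of a walk in $Y^*$ with the same ends.
- **(S2)** For every walk in $Y^*$ between ports, some arc has the same ends, the same flux parity, and no greater $\ell_\sigma$-length.

A summary depends only on the restriction of $\omega$ to $Y$. A single edge has a trivial summary, and $\lambda_E=\lambda(s,t)$.

**Lemma 6 (merging).** Let $Y$ be partitioned into regions $Y_1,\dots,Y_m$ with given summaries. Let $N$ be $m$ plus their total number of ports.

1. $\lambda_Y$ can be computed in $\tilde O(N)$ time.
2. If $Y$ is tame and its ports are given, a summary of $Y$ can be computed in $\tilde O(N^2)$ time.

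*Proof.* Let $\mu=\min_i\lambda_{Y_i}$, so that $\lambda_Y\le\mu$. For a threshold $\sigma<\mu$, let $\Gamma_\sigma=\bigcup_i\Gamma_\sigma(Y_i)$.

A walk in $Y^*$ passes from one $Y_i$ to another only at a triangle with a port of each. So (S2) lets us replace its maximal subwalks in the $Y_i$ by arcs of $\Gamma_\sigma$, keeping the flux parity and not increasing $\ell_\sigma$. This applies to every walk between ports of $Y$, and to every cycle that does not lie within a single $Y_i$.

(1) Let $\tau(\sigma)$ be the largest integer $\tau\in[0,\Lambda]$ for which $\Gamma_\sigma$ has no negative cycle under $\ell_\tau$. These integers form an interval containing 0, so binary search with Theorem 3 finds $\tau(\sigma)$. We claim that

$$\lambda_Y=\min\Big(\mu,\ \min_{\sigma<\mu}\tau(\sigma)\Big).$$

For $0\le\tau\le\lambda_Y$, no simple cycle of $Y^*$ is negative under $\ell_\tau$. By (S1), $\tau(\sigma)\ge\lambda_Y$ for every $\sigma$.

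Now suppose $\lambda_Y<\mu$, and let $C$ be a cycle attaining $\lambda_Y$. It does not lie within a single $Y_i$. So for any threshold $\sigma<\mu$, replacement gives a closed walk $C'$ in $\Gamma_\sigma$ with odd flux and

$$\ell_\sigma(C')\le\lambda_Y-\sigma.$$

If $\lambda_Y=0$, take $\sigma=1-1/M$. Then $\ell_\sigma(C')<0$, so $C'$ has positive flux and $\ell_1(C')<0$. Thus $\tau(\sigma)=0$.

Otherwise take $\sigma=2^{\lfloor\log_2\lambda_Y\rfloor}-1/M$, so that $\sigma<\lambda_Y<2\sigma$. Expand $C'$ by (S1) and decompose the result into simple cycles. Their $\ell_\sigma$-lengths are:

- at least $0$ for flux $0$;
- at least $\lambda_Y-\sigma>0$ for flux $+1$;
- at least $\sigma>\lambda_Y-\sigma$ for flux $-1$.

So no cycle has flux $-1$, and at most one has flux $+1$. Since the total flux is odd, $\omega(C')=1$. Hence $c(C')\le\lambda_Y$ and $\tau(\sigma)\le\lambda_Y$, proving the claim.

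(2) Fix a threshold $\sigma<\lambda_Y$. Form the double cover of $\Gamma_\sigma$: its vertices are pairs $(f,b)$ with $b\in\mathbb Z_2$, and an arc adds its flux to $b$. A matrix with fluxes $x_i+y_j$ lifts to two copies of itself, with row $i$ on sheet $x_i+b$ and column $j$ on sheet $y_j+b$, for $b=0,1$.

So the cover is a Monge graph of size $\tilde O(N)$, with no negative cycle under the integer weights $M\ell_\sigma$. Run Theorem 3 from each of the at most $N$ ports of $Y$. By (S1) and replacement, this gives the least length of a walk in $Y^*$ of each parity between any two ports. Now apply Lemma 5 with $\nu=2$ to each component of $Y^*$ that has ports. ∎

## 5. Proof of Theorem 1

### The decomposition

We use the recursive division of Klein, Mozes and Sommer [KMS], computable in linear time. It is a tree of connected subgraphs, called *pieces*, on levels $0,\dots,L$, where $2^L=\Theta(n)$ and the root is $G$. The *holes of a piece* are its faces that are not faces of $G$. Its *rim* is the set of edges on its holes. The tree has these properties:

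- Level $i$ has $O(n/2^i)$ pieces. Each has $O(2^i)$ edges, $O(1)$ holes and $O(2^{i/2})$ rim edges.
- An edge in two pieces of one level is on the rim of both.
- Each piece above level 0 is the union of its $O(1)$ children.

For the last property, put $r_i=r_02^i$. Take as level $i$ the topmost nodes of the binary tree of [KMS] with at most $r_i$ vertices and at most $c_0\sqrt{r_i}$ boundary vertices. Three steps of their recursion reduce each of these counts to three quarters of its value plus $O(\sqrt{r_i})$. For large constants $r_0,c_0$, consecutive levels are therefore $O(1)$ steps apart.

Let $\mathrm{int}(Q)$ be the set of edges of $Q$ not on its rim. It is contained in the interior of every ancestor of $Q$. Hence it is disjoint from every piece that is neither an ancestor nor a descendant of $Q$.

For pieces $R,R'$ on level $i$, possibly equal, let $\mathrm{out}(R,R')$ be the set of edges in neither. The port edges of $\mathrm{int}(R)$ and of $\mathrm{out}(R,R')$ lie on the rims of $R$ and $R'$, so both regions have $O(2^{i/2})$ ports. The first region is tame because $R$ has $O(1)$ holes. The second is tame because $R$ and $R'$ are connected.

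### Fluxes

Choose a representative vertex in each piece. Join it to the representative of the parent by a simple path inside the parent. For each vertex $s$, choose a level-0 piece containing $s$, and a path inside it from $s$ to its representative.

Each vertex or piece $X$ now has a *chain* of pieces leading to the root, and a walk of $O(n)$ edges to the root's representative. Let $\omega_X$ be the flux of that walk. It can be evaluated on any dart with $O(\log n)$ dictionary lookups. The query $(s,t)$ uses the flux $\omega_s-\omega_t$.

Let $\mathcal A(Q)$ be the set of children of proper ancestors of $Q$. It has $O(\log n)$ members. We use the following observation.

**(∗)** If the chain of $X$ contains a piece other than $Q$ on the level of $Q$, then $\omega_X$ agrees on $\mathrm{int}(Q)$ with $\omega_A$ for some $A\in\mathcal A(Q)$.

Indeed, let $A$ be the highest piece of the chain that is not an ancestor of $Q$. Then $\omega_X-\omega_A$ is supported in $A$, which is disjoint from $\mathrm{int}(Q)$.

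### Preprocessing

For every piece $Q$ and all $A,B\in\mathcal A(Q)$, compute a summary of $\mathrm{int}(Q)$ for $\omega_A-\omega_B$. Work from the bottom up. On level 0, merge single edges. On level $i>0$, the region $\mathrm{int}(Q)$ is partitioned into the interiors of the children and $O(2^{i/2})$ single edges. The required summaries exist because $\mathcal A(Q)\subseteq\mathcal A(Q')$ for every child $Q'$. By Lemma 6, each piece costs $\tilde O(2^i)$, and the total is $\tilde O(n)$.

Now choose a level $i$ with $2^i=\Theta(r)$. For $j=L,L-1,\dots,i$ and all pieces $R,R'$ on level $j$, compute a summary of $\mathrm{out}(R,R')$ for $\omega_R-\omega_{R'}$. On level $L$ the region is empty. Otherwise, let $P,P'$ be the parents of $R,R'$. The region is partitioned into:

- $\mathrm{out}(P,P')$, on which the flux equals $\omega_P-\omega_{P'}$;
- the interiors of the other children of $P$ and $P'$, whose summaries are available by (∗);
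- $O(2^{j/2})$ single edges from the rims of those children.

By Lemma 6, the total time is $\sum_{j\ge i}(n/2^j)^2\,\tilde O(2^j)=\tilde O(n^2/r)$.

### Queries

Let $R,R'$ be the level-$i$ pieces in the chains of $s$ and $t$. Call the pieces of these two chains on levels at most $i$ *open*. Partition $E$ into $\mathrm{out}(R,R')$, the interiors of the non-open children of open pieces, and single edges. Each single edge is on the rim of such a child or lies in an open level-0 piece.

An open piece on level $j$ contributes $O(2^{j/2})$ ports, so the total is $O(\sqrt r)$. On $\mathrm{out}(R,R')$, the flux $\omega_s-\omega_t$ equals $\omega_R-\omega_{R'}$. The summaries of the interiors are available by (∗). Lemma 6(1) therefore returns $\lambda_E=\lambda(s,t)$ in $\tilde O(\sqrt r)$ time. This proves part 1.

For part 2, take $r=\min\{n,(n^2/k)^{2/3}\}$.

For part 3, keep only the summaries of interiors on levels at most $i$. An updated edge is interior to at most one piece per level, and recomputing their summaries takes $\tilde O(2^i)$ time. A query opens both chains and every piece above level $i$, and needs no outer region. Its partition has $O(n/2^{i/2}+2^{i/2})$ ports. Take $2^i=\Theta(n^{2/3})$. ∎

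## 6. Proof of Theorem 2

By subdividing edges and adding vertices and zero-capacity edges, make $G$ a simple triangulation with $O(n+g)$ edges. Multiply all capacities by $2|E|+1$ and then add 1 to each. All capacities are now positive, and integer division recovers the original answers. Let $\Lambda$ exceed the new total capacity.

Regions and ports are defined as before. Call a region $Y$ an *annulus* if $K=Y^*$ is connected, is planar with its inherited rotation system, and has at most two holes. Every other face of $K$ surrounds a single vertex of $G$, called an *inner* vertex of $Y$.

Let $\omega_Y$ be the flux of a simple curve joining the two holes and crossing each edge at most once. If there is only one hole, put $\omega_Y=0$.

### One summary for every flow value

**Lemma 7.** Let $Y$ be an annulus with $m$ edges and $k$ ports, and write $\ell_\rho=c-\rho\omega_Y$. Let $J$ be the interval of values $\rho$ for which $K$ has no negative cycle. In $\tilde O(m+k^2)$ time we can compute $J$ and a labelled Monge graph $\Gamma(Y)$ of size $\tilde O(k)$ that satisfies (S1) and has the following property.

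If $\rho\in J$ and $\varphi$ is feasible for $\Gamma(Y)$ under $\ell_\rho$, then there is a potential $\varphi'$, feasible for $K$ under $\ell_\rho$, such that $\varphi'-\varphi$ is constant on the ports of each hole.

*Proof.* We compute distances between ports by finding a feasible potential (Theorem 3, with $1\times1$ matrices) and then applying Klein's algorithm [Kle]. After near-linear preprocessing of a plane graph, that algorithm returns the distance from any vertex of a fixed face to any other vertex in logarithmic time.

With one hole, store all distances between ports by Lemma 5, and put $\varphi'(f)=\min_p(\varphi(p)+\mathrm{dist}(p,f))$. So assume there are two holes, with port sets $I$ and $O$. The endpoints of $J$ are then integers of opposite signs, found by binary search.

*Step 1: fluxes of shortest paths.* Call $\rho\in J$ *generic* if it is not a fraction with denominator at most $2m$. For generic $\rho$, all simple shortest $p$-$q$ paths have the same flux $w_\rho(p,q)$. This flux is nondecreasing in $\rho$ and changes only at nongeneric values.

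Draw $K$ in a cylinder, extending the ports to its two boundary circles without crossing the curve that defines $\omega_Y$. We use two elementary facts:

- A simple arc with both ends on one circle has flux $0$ or $\pm1$.
- The fluxes of two noncrossing simple arcs from the first circle to the second differ by at most 1.

Fix $p_0\in I$ and $q_0\in O$. Shortest paths with a common start, or a common end, can be chosen not to cross. So for $p\in I$ and $q\in O$,

$$|w_\rho(p,q)-w_\rho(p_0,q_0)|\le2,\qquad |w_\rho(q,p)-w_\rho(q_0,p_0)|\le2. \tag{1}$$

Let $J_0$ be the closure of the set of generic $\rho$ with $|w_\rho(p_0,q_0)+w_\rho(q_0,p_0)|\le5$. It is empty or an interval of length at least $1/(4m^2)$, and binary search finds it.

For ports on the same hole, $w_\rho$ varies by at most 2 over $J$. For ports on different holes, monotonicity and (1) show that it varies by at most 14 over $J_0$.

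*Step 2: the stored arcs.* For each nonempty interval $[\rho_1,\rho_2]\in\{J,J_0\}$, choose $\sigma$ in its middle third, with odd numerator and a sufficiently large power of two as denominator. Compute the distances between ports in the 50-fold cyclic cover of $K$. This cover is planar, with its ports on two faces. Apply Lemma 5 with $\nu=50$. Let $\Gamma(Y)$ be the union of the resulting graphs.

We claim that if $w_\rho(p,q)$ varies by at most 14 over $[\rho_1,\rho_2]$, then $\Gamma(Y)$ stores an $\ell_\rho$-shortest $p$-$q$ walk for every $\rho$ in that interval. By continuity, it suffices to treat generic $\rho$.

Let $\pi$ be shortest at $\rho$, with flux $w$. Let $\pi_2$ be shortest just below $\rho_2$, and hence also at $\rho_2$. Its flux $w_2$ lies in $[w,w+14]$. For any $p$-$q$ walk $\pi'$ with flux $w'\ge w+50$,

$$c(\pi')-c(\pi)\ \ge\ \rho_2(w'-w_2)+\rho_1(w_2-w)\ \ge\ \rho_2(w'-w)-14(\rho_2-\rho_1)\ >\ \sigma(w'-w).$$

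So $\ell_\sigma(\pi')>\ell_\sigma(\pi)$. The case $w'\le w-50$ is symmetric. The walk stored for the residue of $w$ therefore has flux exactly $w$ and capacity at most $c(\pi)$. This proves the claim.

*Step 3: extending the potential.* Let $d(p,q)$ be the $\ell_\rho$-distance in $K$ plus $\varphi(p)-\varphi(q)$. By Step 2, $d\ge0$ for ports on the same hole. Let $a$ and $b$ be the minima of $d$ over $I\times O$ and $O\times I$. We show that $a+b\ge0$.

If $\rho\in J_0$, Step 2 gives $a,b\ge0$. Otherwise, realize $a$ and $b$ by simple paths that are also shortest at a nearby generic value outside $J_0$. By (1), the sum of their fluxes has absolute value at least $6-4=2$. They cross the cylinder in opposite directions, so they must share a vertex. Exchanging suffixes gives two walks, each with both ends on one hole. Hence $a+b\ge0$.

Now add $a$ to $\varphi$ on the ports in $O$. Then $d\ge0$ for all pairs of ports. So $\varphi'(f)=\min_p(\varphi(p)+\mathrm{dist}(p,f))$ is feasible for $K$ and agrees with the shifted $\varphi$ at every port. ∎

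### Cutting into annuli

**Lemma 8.** Let $F$ be a connected plane multigraph with triangular faces, $m$ edges and $h\ge1$ marked vertices. In $O(hm)$ time we can find a set $Z$ of $O(h\sqrt m)$ edges with this property: in the plane graph formed by $Z$ and the marked vertices, every face touches at most two components.

*Proof.* Run breadth-first search from a marked vertex. Let $D=\lceil\sqrt m\rceil$. Select the positive depths in one residue class modulo $D$, chosen so that at most $\sqrt m$ edges have both ends at the same selected depth.

The depth of a triangle is the least depth of its corners. For selected $z$, the triangles of depth less than $z$ are connected in the dual. So each dual component of the triangles of depth at least $z$ has connected complement. It is therefore a disc bounded by a simple cycle, and the vertices of this cycle have depth $z$. These discs form a laminar family.

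Mark one triangle at each marked vertex. Group the discs by the nonempty set of marked triangles they contain. There are fewer than $2h$ groups, and each is a chain. Put into $Z$ the boundaries of the outermost and innermost discs of each group. Also add the first $D$ edges of the search path towards the root from each marked vertex, and from one vertex of each of these cycles.

The part between the two cycles of a group has two boundary components and no marked vertex in its interior. Every other part lies directly inside an innermost disc, of depth $z$ say, or contains the root. Its inner cycles and marked vertices have depth at most $z+D$, or at most $D$ in the root part. The added paths therefore connect all of them to its outer cycle, or to the root. Since every added path is attached to a chosen cycle or a marked vertex, no face touches more than two components. ∎

A triangulation of positive genus with $n'$ vertices has a noncontractible cycle of $O(\sqrt{n'})$ edges [AH]. A shortest one can be found deterministically in $\mathrm{poly}(g)\,\tilde O(n')$ time [CCE].

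Cut along such a cycle and cap both copies with cones. After fewer than $2g$ repetitions, we have $O(g)$ plane triangulations of total size $\mathrm{poly}(g)\,n$. Call the cone edges and the copies of cut edges *artificial*. There are $\mathrm{poly}(g)\sqrt n$ of them. Each is connected through artificial edges to one of $O(g)$ cone vertices.

Build the decomposition of Section 5 for each plane triangulation. For each piece $P$, triangulate every hole with one new vertex. Mark these new vertices and the cone vertices in $P$, and apply Lemma 8.

Consider the edges of $\mathrm{int}(P)$ that are neither artificial nor in $Z$. Every other edge of the triangulated piece is in $Z$, or is connected to a marked vertex without using the edges under consideration. By Lemma 8, the edges under consideration therefore form annuli, one for each dual component. Apply Lemma 7 to each annulus.

A level-$i$ piece with $a_P$ artificial interior edges has $O(g2^{i/2}+a_P)$ ports in its annuli. On each level, $\sum_P a_P\le\mathrm{poly}(g)\sqrt n$. The total preprocessing time is therefore $\mathrm{poly}(g)\,\tilde O(n)$.

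For a query $(s,t)$, open every root. Also open the chain of each of $s,t$ that does not lie on a cut cycle. As in Section 5, the non-open children of open pieces give a partition of $E$ into stored annuli and single edges, with $\mathrm{poly}(g)\sqrt n$ ports in total. Both $s$ and $t$ are incident to a single edge of this partition, so neither is an inner vertex of an annulus.

### Answering the query

Fix a tree–cotree decomposition with spanning tree $T$. Let $\eta_1,\dots,\eta_{2g}$ be the unit circulations around the fundamental cycles of its $2g$ leftover edges. Let $\omega$ be the unit flow along the $s$-$t$ path in $T$. For $z=(\tau,x_1,\dots,x_{2g})$, put

$$\xi_z=\tau\omega+\sum_i x_i\eta_i.$$

For a potential $\varphi$ and a dual dart $uv$, write $d\varphi(uv)=\varphi(v)-\varphi(u)$. Every feasible flow of value $\tau$ has the form $\xi_z+d\varphi$ [CEN]. Here $|x_i|\le\Lambda$, because $\pm x_i$ is the flow across a fundamental cycle of the cotree.

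On an annulus $Y$ of the partition, $\xi_z$ sums to zero around every face other than the holes. Hence $\xi_z=\rho_Y\omega_Y+d\psi_Y$ on $Y$, where $\rho_Y$ and $\psi_Y$ are linear in $z$.

To evaluate $\rho_Y$, and $\psi_Y$ at the ports, it suffices to sum $\xi_z$ around one hole and along the paths to the ports in a fixed spanning tree of $Y^*$. For the $\eta_i$, these sums are precomputed. For $\omega$, write it as the difference of the root paths of $s$ and $t$ in $T$. For the root path of $s$, an edge contributes $\pm1$ to the sum for port $p$ exactly when $s$ is below it in $T$ and $p$ is below it in the tree of $Y^*$. In preorder coordinates this condition is a rectangle. So a range tree of size $\tilde O(|Y|)$ returns each sum in $\tilde O(1)$ time. The sum around the hole is the one-dimensional case.

Say that $z\in[-\Lambda,\Lambda]^{2g+1}$ *passes* if both of the following hold:

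1. For every annulus $Y$ of the partition, $\rho_Y$ lies in its interval $J$.
2. The union of the graphs $\Gamma(Y)$ and the single edges has no negative cycle, where each arc has the $(c-\xi_z)$-length of the walk it represents.

On $\Gamma(Y)$ these lengths are $\ell_{\rho_Y}-d\psi_Y$, so the union is a Monge graph. Theorem 3 tests whether $z$ passes in $\mathrm{poly}(g)\,\tilde O(\sqrt n)$ time, provided $z$ has $\mathrm{poly}(g,\log(nU))$ bits.

**Claim.** The largest $\tau$ among passing points is $\lambda(s,t)$.

If $\xi_z+d\varphi$ is a feasible flow, then the dual graph has no negative cycle under $c-\xi_z$, so $z$ passes.

Conversely, suppose $z$ passes, and let $\varphi$ be a feasible potential for the union graph. For each $Y$, apply Lemma 7 to $\varphi+\psi_Y$ to obtain $\varphi'_Y$. Define $f=\xi_z+d\varphi$ on the single edges, and $f=\rho_Y\omega_Y+d\varphi'_Y$ on each annulus $Y$. Then $f\le c$ on every dart.

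It remains to check that $f-\xi_z$ sums to zero around every vertex of $G$. On $Y$ it equals $d(\varphi'_Y-\psi_Y)$, which settles the inner vertices. The dual cycle around any other vertex splits into single edges and maximal runs within annuli. Each run joins two ports of the same hole. So each of these parts contributes $\varphi(\text{end})-\varphi(\text{start})$, and the sum telescopes to zero. Thus $f$ is a feasible flow of value $\tau$, which proves the claim.

The passing points form a convex polytope inside a known box. Since all capacities are at least 1, it contains the ball of radius $1/(2g+1)$ about the origin.

A linear function can be maximized to additive error $\delta$ over a convex body given by a membership oracle, a known inner ball and an outer radius. The algorithm is deterministic, and its time and number of oracle calls are polynomial in the dimension and in the bit lengths of these data and of $\delta$ [GLS, §4.3]. So $\mathrm{poly}(g,\log(nU))$ tests determine the largest $\tau$ to within $1/3$. Rounding gives the integer $\lambda(s,t)$. ∎
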